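\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\SO}{SO}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
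\newtheorem{rem}{Remark}

\title{Isolated Noether--Lefschetz points have unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When the base of a family of projective varieties has dimension equal to the varying part of $h^{0,2}$, the Picard number is expected to jump at a dense set of isolated points. These points are algebraic, and they generalize the CM points of a modular curve. We prove that their degrees are unbounded as soon as one of them exists, with no Shimura structure and no restriction on the dimension of the base. For regular varieties with big monodromy, such as surfaces of high degree in a Calabi--Yau threefold, we prove that the field generated by these points is infinitely ramified above all but finitely many primes.
\end{abstract}

\maketitle

\section{Introduction}

The Noether--Lefschetz locus of a family of projective varieties is the set of parameters at which the fibre acquires extra line bundles. Asking a given class in $H^2$ to have type $(1,1)$ imposes $h$ equations on the parameter, where $h$ is the dimension of the varying part of $H^{0,2}$. If the base has dimension exactly $h$, one therefore expects isolated solutions. The oldest instance is the family $E\times E$ over a modular curve, where the solutions are the CM points.

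Isolated Noether--Lefschetz points also occur far from any Shimura variety. A sufficiently ample linear system on a threefold with trivial canonical bundle has exactly the critical dimension. This coincidence underlies Voisin's theorems on the Griffiths group and on the integral Hodge conjecture for Calabi--Yau threefolds \cite{Voi00,Voi06}, and Totaro's extension of the latter \cite{Tot}. Curves of genus $6$ with real multiplication give another example. Such points belong to the typical Hodge locus of Baldi, Klingler and Ullmo \cite{BKU}. Their distribution over $\C$ is by now well studied: they are dense by an argument of Green \cite[\S5]{CHM}, and there are general existence criteria due to Eterovi\'c and Scanlon \cite{ES} and to Khelifa and Urbanik \cite{KU}.

Much less is known about their arithmetic. If the family is defined over a number field, the isolated points are algebraic and are permuted by the Galois group. The first question is whether the orbits are large, which for the modular curve is the class number problem. Existing lower bounds need additional structure. For special points of Shimura varieties there is class field theory. When the base is a curve, the open image theorem of Cadoret and Tamagawa \cite{CT} leaves only finitely many points of bounded degree, and height bounds give large orbits for atypical points on certain curves \cite{HP,Papas}. For a general family over a base of higher dimension, we know of no earlier result which rules out that all the isolated points are defined over a single number field.

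In this paper we prove that the degrees are always unbounded. Theorem~\ref{T:main} starts from one reduced isolated point and produces infinitely many others, whose degree is at least a constant times the length of the new cohomology class. This is the order of growth of class numbers, so the exponent cannot be improved in general. It follows that the points of degree greater than any given bound are Zariski dense. The new points are wildly ramified at a prime $p$, which can be chosen in a set of positive density. For regular varieties with big monodromy, Theorem~\ref{T:all} gives unbounded ramification at all but finitely many primes. We do not prove that the degree tends to infinity along \emph{every} generic sequence of points; see Question~\ref{Q}.

The method is to reduce a point and its line bundle modulo $p$, raise the line bundle to the power $p^k$, and lift the result back to characteristic zero in a new way. For elliptic curves this gives the quasi-canonical liftings of Serre--Tate and Gross \cite{Gross}. For ordinary K3 surfaces it is described by the canonical coordinates of Deligne--Illusie \cite{DI} and by Nygaard \cite{Nyg}. Townsend \cite{Town} has recently used Serre--Tate coordinates to study the $p$-adic distribution of isogeny points on curves in $Y(1)^2$. In our setting the deformation space has no group structure, and ordinary primes are not known to exist. We show that a single unit root of Frobenius suffices: it determines a map from the formal multiplicative group to the base which sends roots of unity to Noether--Lefschetz points. A trace argument of Ogus \cite{Ogus} supplies the unit root. To reach the remaining primes we count equations, as in Deligne's lifting theorem for K3 surfaces \cite{Del81}, and use the Ax--Schanuel theorem to exclude components lying in characteristic $p$.

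As examples, we apply both theorems to surfaces in an arbitrary Calabi--Yau threefold over a number field, and the first to curves of genus $6$ with real multiplication.

\section*{Notation}
Throughout, $K\subset\C$ is a number field and $\overline K$ is its algebraic closure in $\C$. The \defi{degree} of an algebraic point $s$ is $[K(s):K]$. The Hodge filtration is $F^\bullet$ and the Gauss--Manin connection is $\nabla$. For a prime $p$ we put $\FF=\overline{\FF}_p$, $W=W(\FF)$ and $K_0=W[1/p]$, and we normalize the valuation on $\overline{K}_0$ by $v_p(p)=1$.

\section{Preliminaries}

Let $Y$ be a smooth projective variety over $K$ with an ample class $\theta$, and let $B$ be a smooth variety over $K$, both geometrically connected. Let $\X\subset Y\times B$ be a closed subscheme, smooth over $B$, whose fibres $X_s$ are geometrically connected of dimension $n\ge2$. Assume that $H^2(Y,\Q)\to H^2(X_s,\Q)$ is injective. Let $V_s$ be the orthogonal complement of its image for the form
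\[(a,b)=\int_{X_s}a\,b\,\theta^{n-2}.\]
By the Hodge--Riemann relations, $H^2(X_s)=H^2(Y)\oplus V_s$. The spaces $V_s$ form a polarized variation of Hodge structure $V$, and we use the same letter for its de Rham and \'etale realizations. Put $r=\operatorname{rank}V$ and $h=\operatorname{rank}V/F^1V$. Taking $Y$ to be a projective space covers any projective family, with $V$ the primitive cohomology.

\begin{defin}
The family is \defi{balanced} if $\dim B=h\geq1$.
\end{defin}

All families below are balanced.

\begin{defin}
For $s\in B(\C)$ and $v\in F^1V_s$, let $\NL(v)$ be the analytic germ at $s$ on which the horizontal extension of $v$ lies in $F^1V$. A \defi{Noether--Lefschetz pair} $(s,\lambda)$ consists of a point $s$ and a nonzero class $\lambda=c_1(L)\in V_s$, with $L$ a line bundle on $X_s$. Its \defi{length} is $\|\lambda\|=\sqrt{-(\lambda,\lambda)}$. The pair is \defi{isolated} if $\dim\NL(\lambda)=0$, and we then call $s$ an \defi{isolated Noether--Lefschetz point}.
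\end{defin}

\begin{defin}
For $v\in F^1V_s$, choose a local section $\tilde v$ of $F^1V$ through $v$ and define
\[Q_v\colon T_sB\longrightarrow V_s/F^1V_s,\qquad w\longmapsto \nabla_w\tilde v .\]
This does not depend on $\tilde v$. A Noether--Lefschetz pair is \defi{nondegenerate} if $Q_\lambda$ is invertible.
\end{defin}

The image in $V/F^1V$ of the horizontal extension of $v$ has derivative $-Q_v$ at $s$. Thus nondegeneracy says that $\NL(\lambda)$ is a reduced point. The next lemma lets us construct isolated pairs over $p$-adic fields.

\begin{lem}\label{L:alg}
Let $\Omega\supset\overline K$ be algebraically closed, let $s\in B(\Omega)$, and let $L$ be a line bundle on $X_s$ with $0\ne\lambda=c_1(L)\in V_s$. Consider the condition
\begin{itemize}
\item[$(*)$] every irreducible component of $\Pic_{\X/B}\otimes\,\Omega$ through $[L]$ maps to the point $s$.
\end{itemize}
If $Q_\lambda$ is invertible, then $(*)$ holds. If $(*)$ holds, then $(s,\lambda)$ is defined over $\overline K$ and is an isolated pair. Conversely, every isolated pair satisfies $(*)$ over $\C$.
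\end{lem}

\begin{proof}
If $(*)$ fails, then $L$ extends along a nonconstant formal arc in $B$ through $s$. The Chern class of the extension is horizontal and lies in $F^1$. So the first nonzero Taylor coefficient of the arc is killed by $Q_\lambda$, and over $\C$ the pair is not isolated.

Suppose that $(*)$ holds. The components of the Picard scheme are defined over $\overline K$, hence so is $s$, and $L$ is algebraically equivalent to a line bundle over $\overline K$. Since $\Pic^0_{\X/B}$ is smooth over $B$, this line bundle also satisfies $(*)$. If $\NL(\lambda)$ contained a curve germ, the exponential sequence would extend the line bundle along it, contrary to $(*)$.
\end{proof}

\begin{lem}[Green]\label{L:Green}
Suppose that there is an isolated pair, or that $Q_v$ is invertible for some $s\in B(\C)$ and $v\in F^1V_s$. Then the points underlying nondegenerate pairs are dense in $B(\C)$.
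\end{lem}

\begin{proof}
Over a small ball around $s$, parallel transport gives a holomorphic map $\pi$ from the total space of $F^1V$ to $V_s\otimes\C$. Both spaces have dimension $r$, the fibre over $v$ is $\NL(v)$, and $\pi$ is a local isomorphism at $(t,v)$ exactly when $Q_v$ is invertible. An isolated point in a fibre forces $\pi$ to be generically a local isomorphism, so the first hypothesis implies the second.

Invertibility of $Q_v$ is a Zariski open condition. Hence for $t$ in a dense open subset of $B$ it holds for some $v\in F^1V_t$. By Griffiths transversality $Q_v$ depends only on $v$ modulo $F^2$. The real $(1,1)$-classes are Zariski dense in $F^1/F^2$, so we may take $v$ real. Every rational vector close to $v$ is then the image under $\pi$ of a point close to $(t,v)$. A multiple of this vector is the class of a line bundle, by the Lefschetz $(1,1)$ theorem.
\end{proof}

\subsection{The residue disc of a nondegenerate pair}

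\begin{notation}\label{N:disc}
Fix a nondegenerate pair $(s,\lambda)$. After enlarging $K$ we may assume that $s\in B(K)$ and $\lambda=c_1(L)$ with $L$ defined over $K$. Shrink $B$ so that it is affine, with \'etale coordinates $t_1,\dots,t_h$ vanishing at $s$. Choose $N$, divisible by $2$ and by the primes ramified in $K$, such that all these data have smooth models over $\OO_K[1/N]$ and:
\begin{itemize}
\item the Hodge cohomology groups of $Y$ and $\X/B$ are locally free, and the Hodge--de Rham spectral sequences degenerate;
\item $H^2_{\dR}(\X/B)=(H^2_{\dR}(Y)\otimes\OO_B)\oplus V$ as filtered modules with connection;
\item $Q_\lambda$ is invertible over $\OO_K[1/N]$.
\end{itemize}
Let $\pp$ be a prime of $K$ above $p\nmid N$, and fix an embedding $\overline K\subset\overline K_0$ inducing $\pp$. Write $\overline X$ and $\overline L$ for the reductions of $X_s$ and $L$ over $\FF$. The completed local ring of $B_W$ at the reduction of $s$ is $R=W[[t_1,\dots,t_h]]$, and its generic fibre is the open unit polydisc $\DD$. Finally, put $D=V_s\otimes W\subset H^2_{\mathrm{cris}}(\overline X/W)$.
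\end{notation}

We recall what we need from crystalline cohomology \cite{BO,Katz}. The Frobenius $\varphi$ preserves $H^2(Y)$ and multiplies the form $(\,,)$ by $p^2$, so it preserves $D$. We have $\varphi(\lambda)=p\lambda$ and $\varphi(F^1D)\subset pD$. Every $v\in D[1/p]$ extends to a horizontal section $v(t)$ of $V\otimes K_0[[t]]$, which converges on $\DD$.

Give $A=W[[x]]$ the Frobenius lift $\sigma$ with $\sigma(x)=(1+x)^p-1$. An element $\tau\in(xA)^h$ defines a map $R\to A$, and hence a smooth projective family over $A$. The module $V_\tau=V\otimes_RA$ then has a $\sigma$-semilinear Frobenius $\Phi$, which reduces to $\varphi$ modulo $x$ and satisfies
\begin{equation}\label{E:Phi}
\Phi(F^1V_\tau)\subset pV_\tau,\qquad \Phi\bigl(v(\tau)\bigr)=(\varphi v)(\tau)\quad\text{for }v\in D[1/p].
\end{equation}
The first property holds because a lift of Frobenius is divisible by $p$ on forms of positive degree. The second holds because both sides are horizontal and agree at $x=0$.

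\begin{prop}\label{P:BO}
Let $E/K_0$ be a finite extension and let $t\in\DD(E)$. Then $\lambda(t)\in F^1V_t$ if and only if $\overline L^{p^j}$ extends to $\X_t/\OO_E$ for some $j\ge0$. The de Rham class of such an extension is $p^j\lambda(t)$.
\end{prop}

\begin{proof}
This is the theorem of Berthelot and Ogus \cite[Theorem~3.8]{BO}, together with the compatibility of their comparison isomorphism with Chern classes and with parallel transport. See also \cite[\S4]{MP}.
\end{proof}

We will also need to control the exponent $j$.

\begin{lem}\label{L:exp}
Let $k\ge0$.
\begin{enumerate}[\upshape (a)]
\item The line bundle $\overline L^{p^k}$ extends over $R/(p,t_1^{p^k},\dots,t_h^{p^k})$.
\item If $t\in\DD(E)$ satisfies $\lambda(t)\in F^1V_t$ and $v_p(t_i)\ge p^{-k}$ for all $i$, then $\overline L^{p^k}$ extends to $\X_t/\OO_E$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) On the family over this ring, the $k$th power of the absolute Frobenius factors through a morphism to $\overline X$. The pullback of $\overline L$ under this morphism restricts to $\overline L^{p^k}$ on $\overline X$.

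(b) By (a), $\overline L^{p^k}$ extends to a line bundle $L_1$ on $\X_t\otimes\OO_E/p$. The kernel of $\Pic(\X_t\otimes\OO_E/p)\to\Pic(\overline X)$ is killed by a power of $p$. So Proposition~\ref{P:BO} shows that some power of $L_1$ extends over $\OO_E$. The obstruction to extending $L_1$ to the formal completion $\widehat\X_t$ is therefore a torsion element of $H^2(\widehat\X_t,1+p\OO)$. As $p$ is odd, the logarithm identifies this group with $H^2(\X_t,\OO)$, which is torsion-free. Hence $L_1$ extends formally, and the extension is algebraic by Grothendieck's existence theorem.
\end{proof}

\section{Constructing points of large degree}

We keep Notation~\ref{N:disc}. In \S\ref{S:curve} we use a Frobenius-fixed vector of $D$ to construct Noether--Lefschetz points indexed by the $p$-power roots of unity. In \S\ref{S:cheb} we find primes at which such a vector exists.

\subsection{A formal curve}\label{S:curve}

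\begin{prop}\label{P:curve}
Suppose that $e\in D\smallsetminus pD$ satisfies $\varphi(e)=e$. Then there is $\tau\in(xA)^h$ such that
\[M_\tau:=\lambda(\tau)-\log(1+x)\,e(\tau)\]
lies in $F^1V_\tau$. Moreover, some coordinate of $\tau$ has unit linear coefficient.
\end{prop}

The implicit function theorem gives a solution with coefficients in $K_0$. The point of the proposition is that there are no denominators.

\begin{proof}
Fix an $R$-basis of $V\otimes R$ which contains a basis of $F^1V\otimes R$. Using it, we regard $M_\tau$ for any $\tau\in(xA)^h$ as a power series in $x$ with coefficients in $D[1/p]$. We must arrange that all the coefficients lie in $F^1D$. Since $\sigma(\log(1+x))=p\log(1+x)$, equation \eqref{E:Phi} gives
\begin{equation}\label{E:M}
\Phi(M_\tau)=pM_\tau\qquad\text{for every }\tau.
\end{equation}

Call $\tau$ \emph{$m$-good} if the coefficients of $1,x,\dots,x^{m-1}$ in $M_\tau$ lie in $F^1D$. We construct $m$-good elements $\tau_m$ with $\tau_{m+1}\equiv\tau_m\bmod x^m$, starting from $\tau_1=0$. Given $\tau_m$, write
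\[M_{\tau_m}\equiv M_0+x^mv\pmod{x^{m+1}},\]
where $M_0\in F^1V_{\tau_m}$ is the part of degree less than $m$ and $v\in D[1/p]$.

We claim that $v\in D$. If $m=1$, then $v=-e$. If $m\ge2$, we use $\sigma(x)^m\equiv p^mx^m\bmod x^{m+1}$ to rewrite \eqref{E:M} as
\[x^m\bigl(v-p^{m-1}\varphi(v)\bigr)\equiv p^{-1}\Phi(M_0)-M_0\pmod{x^{m+1}}.\]
The right side is integral by \eqref{E:Phi}. Hence $(1-p^{m-1}\varphi)v\in D$, and $v\in D$ follows by summing a geometric series.

Now put $\tau_{m+1}=\tau_m+x^mw$ with $w\in W^h$. Modulo $x^{m+1}$, this does not change $\log(1+x)e(\tau_m)$, and it adds $x^m(\partial_w\lambda)(0)$ to $\lambda(\tau_m)$. Here $\partial_w\lambda$ is the directional derivative of the coordinates of $\lambda(t)$. The vector $(\partial_w\lambda)(0)$ lies in $D$ because the connection matrix is integral, and it is congruent to $-Q_\lambda(w)$ modulo $F^1D$. As $Q_\lambda$ is invertible over $W$, we can choose $w$ with $Q_\lambda(w)\equiv v\bmod F^1D$. Then $\tau_{m+1}$ is $(m+1)$-good. We take $\tau=\lim\tau_m$.

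The linear coefficient $w$ of $\tau$ satisfies $Q_\lambda(w)\equiv-e\bmod F^1D$. If $w$ were divisible by $p$, we would have $e\in F^1D+pD$, and so $e=\varphi(e)\in pD$, a contradiction.
\end{proof}

\begin{cor}\label{C:points}
In the situation of Proposition~\ref{P:curve}, let $\zeta_k$ be a primitive $p^k$th root of unity, $k\geq 1$, and put $s_k=\tau(\zeta_k-1)\in\DD$.
\begin{enumerate}[\upshape (a)]
\item The point $s_k$ is algebraic and belongs to a nondegenerate pair $(s_k,\lambda_k)$ with $\|\lambda_k\|=p^k\|\lambda\|$.
\item The chosen place of $K(s_k)$ has ramification index $p^{k-1}(p-1)$ over $p$.
\item The point $s$ lies in the Zariski closure of every infinite subset of $\{s_k\}$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The series defining $M_\tau$ converge for $|x|<1$, and $\log\zeta_k=0$. Hence
\[\lambda(s_k)=M_\tau(\zeta_k-1)\in F^1V_{s_k}.\]
Since $v_p(\zeta_k-1)\ge p^{-k}$, Lemma~\ref{L:exp} extends $\overline L^{p^k}$ to $\X_{s_k}$. The extension has class $\lambda_k=p^k\lambda(s_k)$. Intersection numbers can be computed on $\overline X$, so $(\lambda_k,\lambda_k)=p^{2k}(\lambda,\lambda)$. The matrix of $Q_{M_\tau}$ has entries in $A$ and reduces to $Q_\lambda$ modulo $x$, so it is invertible over $A$. Therefore $Q_{\lambda_k}$ is invertible, and Lemma~\ref{L:alg} applies.

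(b) The field $K(s_k)$ lies in $K_0(\zeta_k)$, and one of the coordinates $t_i(s_k)$ is a uniformizer of $K_0(\zeta_k)$.

(c) Let $f$ be a regular function on $B_{\overline K}$ which vanishes at infinitely many $s_k$. Then $f\circ\tau$ is a power series with bounded coefficients in a finite extension of $K_0$, and it has infinitely many zeros in the open unit disc. By Weierstrass preparation it is zero, so $f(s)=0$.
\end{proof}

\subsection{Unit roots}\label{S:cheb}

We can now state the main result.

\begin{thm}\label{T:main}
Let $\X\to B$ be a balanced family over $K$ which has an isolated Noether--Lefschetz point. Then for every $d$, the isolated Noether--Lefschetz points of degree greater than $d$ are Zariski dense in $B$.

More precisely, let $(s,\lambda)$ be any nondegenerate pair. For every prime $p$ in a set of positive density and every $k\ge1$, there is a nondegenerate pair $(s_k,\lambda_k)$ of length $p^k\|\lambda\|$ such that $K(s_k)/K$ has ramification index $p^{k-1}(p-1)$ at some place above $p$. In particular,
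\[[K(s_k):K]\ \ge\ \frac{\|\lambda_k\|}{2\|\lambda\|}.\]
\end{thm}

In view of Corollary~\ref{C:points}, what remains is to find the vector $e$. The following argument is due to Ogus for abelian surfaces \cite{Ogus}; Joshi--Rajan \cite{JR} and Bogomolov--Zarhin \cite{BZ} used it for K3 surfaces.

\begin{lem}\label{L:unit}
After a finite extension of $K$, the following holds for all primes $\pp$ of degree one outside a set of density zero: there is $e\in D\smallsetminus pD$ with $\varphi(e)=e$.
\end{lem}

\begin{proof}
Choose a prime $\ell>2r$ and a Galois-stable lattice $T$ in the $\ell$-adic realization $V_{s,\ell}(1)$. Enlarge $K$ so that its Galois group acts trivially on $T/\ell T$.

Let $\pp\nmid N\ell$ have degree one, and let $a_\pp$ be the trace of geometric Frobenius on $V_{s,\ell}$. It is the difference of the traces on $H^2(X_s)$ and on $H^2(Y)$. By the Weil conjectures and \cite{KM}, it is an integer with $|a_\pp|\le rp$, and it equals the trace of $\varphi$ on $V_s\otimes\Z_p$. If $p\nmid a_\pp$, then $\varphi$ has a unit eigenvalue. The slope zero part of $D[1/p]$ is then nonzero. It is spanned by fixed vectors, and scaling one of them by a power of $p$ gives $e$.

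Suppose instead that $p\mid a_\pp$. The trace $a_\pp/p$ of Frobenius on $T$ is an integer in $[-r,r]$ which is congruent to $r$ modulo $\ell$, so it equals $r$. Let $G$ be the Zariski closure of the Galois image in $\operatorname{GL}(T\otimes\Q_\ell)$. The eigenvalues of any element of the image lie in the torsion-free group $1+\ell\overline\Z_\ell$, so $G$ is connected. If the trace were identically $r$ on $G$, the representation would be unipotent and all its Hodge--Tate weights would vanish. This contradicts $h>0$, by the Hodge--Tate decomposition. So the elements of trace $r$ form a proper closed subset of $G$. They have Haar measure zero in the Galois image, and the corresponding primes have density zero by the Chebotarev theorem \cite[Ch.~I, \S2.2]{Serre}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Given $(s,\lambda)$, take a finite extension $K'/K$ as in Notation~\ref{N:disc} and Lemma~\ref{L:unit}; we may assume that it is Galois over $\Q$. Corollary~\ref{C:points} applies at a place above each prime that splits completely in $K'$, apart from a set of density zero. These primes have density $1/[K':\Q]$. They are unramified in $K'$, so the ramification indices of $K'(s_k)/K'$ and $K(s_k)/K$ agree. This proves the second assertion.

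By Corollary~\ref{C:points}(c), the Zariski closure of the set of isolated points of degree greater than $d$ contains the point of every nondegenerate pair. These points are dense by Lemma~\ref{L:Green}.
\end{proof}

\begin{rem}
For $E\times E$ over a modular curve, a nondegenerate pair $(s,\lambda)$ is a CM point whose discriminant is $O(\|\lambda\|^2)$. Its degree is therefore $O_\varepsilon(\|\lambda\|^{1+\varepsilon})$, and the exponent in Theorem~\ref{T:main} is sharp for this family.
\end{rem}

\begin{question}\label{Q}
In a balanced family, can the isolated Noether--Lefschetz points of degree at most $d$ be Zariski dense?
\end{question}

When $h=1$ the answer is no, by \cite{CT}. Our construction does not decide the question for $h\geq 2$.

\section{Ramification in families with big monodromy}

On a modular curve, CM points ramify at every prime, and liftings of supersingular curves serve as well as liftings of ordinary ones. In this section we prove an analogue which makes no use of unit roots.

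\begin{thm}\label{T:all}
Let $\X\to B$ be a balanced family over $K$ which has an isolated Noether--Lefschetz point. Suppose that $H^1(X_s,\OO)=0$ and $H^2(Y,\OO)=0$, that $r\ge5$, and that the Zariski closure of the monodromy group of $V$ contains $\SO(V_s)$. Then for all but finitely many primes $p$, the fields of definition of the isolated Noether--Lefschetz points have unbounded ramification indices above $p$.
\end{thm}

We assume these hypotheses for the rest of the section. The locus in $\Spec R$ over which $\overline L^{p^k}$ extends is cut out by $h$ equations, and its special fibre has length at least $p^{kh}$. The danger is that it has components of positive dimension in characteristic $p$. We first exclude the analogous components over $\C$, through a very general point and for arbitrary complex classes (Lemma~\ref{L:AS}). We then restate this in terms of jets of bounded order, so that it passes to characteristic $p$ (Lemma~\ref{L:jets}). The locus is then finite and flat (Proposition~\ref{P:flat}), and we show that its points approach the boundary of $\DD$ as $k$ grows.

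\subsection{Horizontal sections in $F^1$}

We use the Ax--Schanuel theorem in the form given by Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem~A]{BCFN}, which extends the theorem of Bakker and Tsimerman \cite{BT}. Let $P\to B$ be a principal bundle under a connected semisimple complex group $G$, with a flat algebraic connection whose differential Galois group is $G$. Suppose that an irreducible analytic subset $U$ of a leaf lies in an algebraic subvariety $\Sigma\subset P$ with $\dim\Sigma<\dim U+\dim G$. Then the image of $U$ in $B$ lies in an irreducible subvariety over which the Galois group is a proper subgroup of $G$. For a regular singular connection, the Galois group is the Zariski closure of the monodromy group.

\begin{lem}\label{L:AS}
If $s\in B(\C)$ is very general, then $\dim\NL(v)=0$ for every nonzero $v\in F^1V_s$.
\end{lem}

\begin{proof}
By the proof of Lemma~\ref{L:Green}, some $Q_v$ is invertible at a general point, so the period map is an immersion there. Take $s$ to be such a point which is also Hodge generic. After passing to an \'etale cover, we may assume that the monodromy group is Zariski dense in $G=\SO(V_s\otimes\C)$. Let $P$ be the component containing the identity in the bundle of isometries $g\colon V_s\otimes\C\to V_t\otimes\C$, and put
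\[\Sigma=\{(t,g)\in P: gv\in F^1V_t\}.\]
The orbit $Gv$ is the quadric $\{u\ne0:(u,u)=(v,v)\}$, of dimension $r-1$. The form does not vanish identically on $F^1V_t$, since $V^{1,1}\neq0$. So the quadric meets $F^1V_t$ in dimension $r-h-1$. Thus $\Sigma$ has codimension $h$ in every fibre of $P$, and $\dim\Sigma=\dim G$.

Suppose that $\NL(v)$ has a component of positive dimension. Its horizontal lift through the identity lies in $\Sigma$. By Ax--Schanuel, $s$ lies on an irreducible subvariety $B'$ of positive dimension whose connected algebraic monodromy group $G'$ is smaller than $G$. The generic Mumford--Tate group of $B'$ contains $G$, because $s$ is Hodge generic, and it normalizes $G'$ by \cite[Theorem~1]{Andre}. Since $r\ge5$, the group $G$ is almost simple, so $G'$ is trivial. The period map is then constant on $B'$, contradicting the fact that it is an immersion at $s$.
\end{proof}

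Choose models over a ring $\OO_K[1/N]$ satisfying the first two conditions of Notation~\ref{N:disc}.

\begin{defin}
For $m\ge2$, let $J_m$ be the $B$-scheme of finite type whose points over a field $\kappa$ are the following pairs $(\gamma,v)$. First, $\gamma$ is a jet $\Spec\kappa[\epsilon]/\epsilon^m\to B_\kappa$ with nonzero tangent vector. Second, $v$ is a section of $\gamma^*F^1V$ with $v(0)\neq0$ and $\nabla_{d/d\epsilon}v\equiv0\bmod\epsilon^{m-1}$.
\end{defin}

\begin{lem}\label{L:jets}
There are an integer $m$ and a nonempty open subscheme $B^\circ$ of the integral model of $B$ over which $J_m$ is empty.
\end{lem}

\begin{proof}
Take $s\in B(\C)$ as in Lemma~\ref{L:AS}, lying over the generic point of the model. Suppose that all the fibres $J_{m,s}$ are nonempty. A countable system of polynomial equations and inequations which is finitely solvable over $\C$ is solvable over $\C$, so $\varprojlim J_{m,s}(\C)$ is nonempty. An element of this limit is a nonconstant formal arc in $\NL(v(0))$, contrary to Lemma~\ref{L:AS}. Hence some $J_m$ has empty generic fibre, and we conclude by Chevalley's theorem.
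\end{proof}

\subsection{Lifting powers of a line bundle}

By Lemma~\ref{L:Green} there is a nondegenerate pair $(s,\lambda)$ with $s\in B^\circ(\overline K)$. We apply Notation~\ref{N:disc} to it. Enlarge $K$ and $N$ so that $s$ is an $\OO_K[1/N]$-point of $B^\circ$, so that $m!$ divides $N$, and so that $H^2_{\dR}(Y)$ is spanned over $\OO_K[1/N]$ by classes of line bundles. The last condition can be met because $H^2(Y,\OO)=0$. All geometric fibres of $\X/B$ now have $H^1(\OO)=H^0(\Omega^1)=0$ and $\dim H^2(\OO)=h$.

The following lemma is well known; compare \cite[\S1]{Ogus79}.

\begin{lem}\label{L:c1}
Let $X$ be smooth and projective over an algebraically closed field of characteristic $p$, with $H^1(X,\OO)=H^0(X,\Omega^1)=0$. Then $c_1\colon\Pic(X)/p\to H^2_{\dR}(X)$ is injective.
\end{lem}

\begin{proof}
Let $Z^1$ be the sheaf of closed $1$-forms. The map factors as
\[\Pic(X)/p\hookrightarrow H^1(\OO^\times/\OO^{\times p})\to H^1(Z^1)\to \mathbb H^2(\Omega^{\ge1})\to H^2_{\dR}(X).\]
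The second arrow is injective because $H^0(\Omega^1)=0$ and the Cartier sequence $0\to\OO^\times/\OO^{\times p}\to Z^1\to\Omega^1\to0$ is exact in the \'etale topology. The third is injective because $Z^1$ is the lowest cohomology sheaf of $\Omega^{\ge1}$. The fourth is injective because $H^1(\OO)=0$.
\end{proof}

The scheme $\Pic_{\X_R/R}$ is separated and unramified over $R$. The point $[\overline L^{p^k}]$ therefore has an open and closed neighbourhood which is a closed subscheme $Z_k=\Spec R/I_k$ of $\Spec R$. It is the largest closed subscheme over which $\overline L^{p^k}$ extends.

\begin{prop}\label{P:flat}
The scheme $Z_k$ is finite and flat over $W$, of degree at least $p^{kh}$.
\end{prop}

\begin{proof}
We first show that $Z_k\otimes\FF$ has dimension zero. If not, it contains an integral curve, with normalization $\Spec\FF[[u]]$. The images of the $t_i$ cannot all lie in $\FF[[u^p]]$, so $dt_i/du\ne0$ for some $i$. Let $\kappa$ be a separable closure of $\FF((u))$, with the derivation $\partial=d/du$. The curve gives a point $b\in B^\circ(\kappa)$ and a line bundle $L'$ on $X_b$ which specializes to $\overline L^{p^k}$.

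Since the Picard scheme is unramified, $\Pic(X_b)=\Pic(X_b\otimes\overline\kappa)$. As $(L',L')\ne0$, we can write $L'=(L'')^{p^a}$ with $L''$ not divisible by $p$. By Lemma~\ref{L:c1}, the class $v=c_1(L'')\in F^1H^2_{\dR}(X_b)$ is nonzero. It lies in $V$, because $L'$, and hence $L''$, has intersection pairing zero with every line bundle from $Y$. It satisfies $\nabla_\partial v=0$, because Chern classes lift to absolute de Rham cohomology.

As $m<p$, the truncated Taylor expansion $f\mapsto\sum_{i<m}\partial^i(f)\epsilon^i/i!$ is a ring homomorphism $\kappa\to\kappa[\epsilon]/\epsilon^m$, and it intertwines $\partial$ with $d/d\epsilon$ modulo $\epsilon^{m-1}$. Applying it to $(b,v)$ gives a point of $J_m$ above $b$. This contradicts Lemma~\ref{L:jets}.

Next, $I_k$ is generated by $h$ elements, by Deligne's argument \cite{Del81}. Indeed, let $\mm$ be the maximal ideal of $R$. The obstruction to extending the line bundle from $R/I_k$ to $R/\mm I_k$ lies in $H^2(\overline X,\OO)\otimes I_k/\mm I_k$. Lift its coordinates to $f_1,\dots,f_h\in I_k$. The line bundle extends modulo $\mm I_k+(f_1,\dots,f_h)$, so this ideal equals $I_k$, and $I_k=(f_1,\dots,f_h)$ by Nakayama's lemma.

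Thus $f_1,\dots,f_h,p$ is a system of parameters of the regular local ring $R$, and hence a regular sequence. So $R/I_k$ is finite and flat over $W$. By Lemma~\ref{L:exp}(a) it surjects onto $R/(p,t_1^{p^k},\dots,t_h^{p^k})$, which gives the bound on the degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:all}]
Let $p\nmid N$, and put $S=\bigcup_kZ_k(\overline K_0)\subset\DD$. The inclusion $Z_k\subset Z_{k+1}$ is induced by multiplication by $p$ on the Picard scheme, which is \'etale in characteristic zero. So the multiplicity of a point of $S$ in $Z_k\otimes K_0$ is the same for all $k$ for which the point occurs. The degrees of the $Z_k$ are unbounded by Proposition~\ref{P:flat}, and therefore $S$ is infinite.

By Proposition~\ref{P:BO}, $S$ is the set of points of the closed analytic subspace of $\DD$ defined by $\lambda(t)\in F^1V_t$. It is countable, so this subspace has dimension zero. In particular it meets each closed polydisc of radius less than $1$ in a finite set. Hence for every $\delta>0$ there is a point $s'\in S$ with $0<v_p(t_i(s'))<\delta$ for some $i$.

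The scheme $Z_k\otimes K_0$ is finite and is open in the Picard scheme over $R[1/p]$. So the line bundle on $X_{s'}$ satisfies condition $(*)$ of Lemma~\ref{L:alg}, and $s'$ is an isolated Noether--Lefschetz point. The field $K(s')$ has a place above $p$ with ramification index greater than $1/\delta$. Since $p$ is unramified in the enlarged field $K$, the same holds over the original one.
\end{proof}

\section{Examples}

\subsection{Surfaces in threefolds with trivial canonical bundle}

Let $Y$ be a smooth projective threefold over $K$ with trivial canonical bundle, let $H$ be very ample, and let $B\subset|aH|$ be the locus of smooth surfaces. Here $V$ is the vanishing cohomology.

\begin{cor}
If $a$ is sufficiently large, then the isolated Noether--Lefschetz points of $|aH|$ have unbounded degree, and those of degree greater than any given bound are Zariski dense. If $H^1(Y,\OO)=0$, their ramification is unbounded above all but finitely many primes.
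\end{cor}

\begin{proof}
By adjunction, the residue map identifies $T_sB=H^0(Y,aH)/H^0(Y,\OO)$ with $F^2V_s$. So the family is balanced. For large $a$, the map $Q_v$ is invertible for a general surface and a general vanishing class $v$ of type $(1,1)$. This is due to Voisin \cite{Voi06} when $H^1(Y,\OO)=0$, and to Totaro \cite[proof of Proposition~5.3]{Tot} in general. Lemma~\ref{L:Green} and Theorem~\ref{T:main} give the first assertion.

Suppose that $H^1(Y,\OO)=0$. Then $H^2(Y,\OO)=0$ by Serre duality, and $H^1(X_s,\OO)=0$ by the Lefschetz theorem. We have $r>2h\ge 6$. The monodromy group of the vanishing cohomology is either finite or Zariski dense in the orthogonal group \cite[\S4.4]{WeilII}, and it is not finite because the period map is nonconstant. So Theorem~\ref{T:all} applies.
\end{proof}

In particular the corollary holds for every smooth quintic threefold and every rigid Calabi--Yau threefold over a number field.

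\subsection{Curves of genus $6$}

Say that a curve $C$ of genus $6$ has \defi{rigid real multiplication} if its Jacobian has a Rosati-symmetric endomorphism which generates a totally real \'etale $\Q$-algebra of degree $6$, and which extends to no nontrivial first-order deformation of $C$.

\begin{cor}
For every $d$, the curves with rigid real multiplication whose field of moduli has degree greater than $d$ are Zariski dense in $\mathcal M_6$.
\end{cor}

\begin{proof}
Let $B$ be an affine open subset of a component of the moduli space of curves of genus $6$ with level $3$ structure. Take for $\X$ the family of Jacobians, embedded in a projective space by a multiple of the principal polarization. Then $h=\binom62=15=\dim B$.

Let $C$ be a nonhyperelliptic fibre. The primitive $(1,1)$-classes on its Jacobian are the trace zero endomorphisms of $H^0(C,K_C)$. Let $v$ be diagonal in a basis $\omega_1,\dots,\omega_6$, with eigenvalues $a_1,\dots,a_6$. For $\xi\in H^1(C,T_C)=H^0(C,2K_C)^\vee$ we have, up to sign,
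\[Q_v(\xi)=\sum_{i<j}(a_j-a_i)\,\xi(\omega_i\omega_j)\;\omega_i^\vee\wedge\omega_j^\vee .\]
So $Q_v$ is invertible exactly when the $a_i$ are distinct and the $15$ products $\omega_i\omega_j$ with $i<j$ are linearly independent. The second condition says that no quadric containing the canonical curve passes through all six coordinate points of $\PP^5$. By Max Noether's theorem these quadrics form a space of dimension $21-15=6$, and six general points impose independent conditions on it. Hence $Q_v$ is invertible for general $v$, and Lemma~\ref{L:Green} and Theorem~\ref{T:main} apply.

A nondegenerate pair gives a symmetric endomorphism of the Jacobian. It acts diagonalizably on $H^0(C,K_C)$, and the formula shows that it has six distinct eigenvalues. So $C$ has rigid real multiplication. Finally, the degree of a point of $B$ and that of its image in $\mathcal M_6$ differ by a bounded factor.
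\end{proof}

\end{document}
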